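\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{standing}[theorem]{Standing assumptions}
\numberwithin{equation}{section}

\newcommand\BC{\mathbb{C}}
\newcommand\BR{\mathbb{R}}
\newcommand\cB{\mathscr{B}}
\newcommand\cH{\mathscr{H}}
\newcommand\cI{\mathscr{I}}
\newcommand\cK{\mathscr{K}}
\newcommand\cL{\mathscr{L}}
\newcommand\cO{\mathscr{O}}
\newcommand\cP{\mathscr{P}}
\newcommand\cT{\mathscr{T}}
\newcommand\cU{\mathscr{U}}
\newcommand\al{\alpha}
\newcommand\ga{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
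\newcommand\vep{\varepsilon}
\newcommand\vr{\varrho}
\newcommand\e{\mathrm{e}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\One{\mathbf{1}}
\newcommand\norm[2]{\Vert #1\Vert_{#2}}
\newcommand\opnorm[2]{|\!|\!| #1 |\!|\!|_{#2}}

\begin{document}

\title[The Clerc--Stein phenomenon in variable curvature]
{Green kernels, absolutely continuous spectrum\\
and the Clerc--Stein phenomenon\\
on certain negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the universal cover of a closed Riemannian manifold of negative
curvature, and let $b$ be the bottom of the spectrum of its Laplacian $\cL$.
We prove that the kernel of $(\cL-\la)^{-1}$ continues to a holomorphic
function of $\sqrt{b-\la}$ in a full neighbourhood of the origin, with
estimates on all of $M\times M$. It follows that the spectrum of $\cL$ begins
with an interval where it is purely absolutely continuous, and that the heat
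kernel has a complete asymptotic expansion for large time. We deduce a version
in variable curvature of the theorem of Clerc and Stein: if $m(\cL)$ is
bounded on $L^p(M)$ for some $p\neq2$, or from a Hardy-type space $X^k(M)$ to
$L^1(M)$, then $m$ extends holomorphically to a disc centred at $b$.
Corresponding results are proved for symmetric random walks on hyperbolic
groups.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of J.-L.~Clerc and E.M.~Stein \cite{CS} asserts that on a
symmetric space of the noncompact type every spherical $L^p$ multiplier,
$p\neq2$, extends to a bounded holomorphic function in a tube. Nothing of the
kind is true on $\BR^n$. The mechanism is already visible on the three
dimensional hyperbolic space. There the nonnegative Laplace--Beltrami operator
$\cL$ has spectrum $[1,\infty)$, and the kernel of $(\cL-1+\zeta^2)^{-1}$ at
distance $r$ is
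\begin{equation}\label{f: H3}
\frac{\e^{-\zeta r}}{4\pi\sinh r}.
\end{equation}
This function continues holomorphically through $\zeta=0$. Its odd part gives
the spherical functions, which diagonalise $\cL$ and, for each $q>2$, belong to
$L^q$ when the complex number $\zeta$ is small enough.

Much work has gone into extending harmonic analysis from symmetric spaces to
manifolds with bounded geometry and spectral gap. Multiplier theorems were
obtained in \cite{CGT,T}. Mauceri, Meda and Vallarino introduced Hardy-type
spaces $X^k(M)$ that give endpoint estimates for Riesz transforms and for
multipliers whose kernels are singular at infinity \cite{MMV1,MMV2}. In
\cite{MMV3} they identified the duals of these spaces and showed that such
estimates may be tested on atoms. For the Riesz transform an endpoint estimate
is now known on every complete noncompact manifold \cite{CJLL}. For
multipliers the theory is one-sided. All the theorems just quoted assume that
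the multiplier is holomorphic. As far as we know, this has been shown to be
\emph{necessary} only where explicit Fourier analysis is available, for
instance on symmetric spaces and on certain Lie groups \cite{CS,CM,LMS}.

In this paper we prove that holomorphy is necessary on the universal cover $M$
of any closed manifold of negative curvature. These are the basic nonsymmetric
examples of the manifolds considered in \cite{MMV3}. To do so we establish an
analogue of \eqref{f: H3} near the bottom $b$ of the spectrum.

The difficulty is that $M$ has no model at infinity. For asymptotically
hyperbolic manifolds the resolvent was continued in \cite{MM}, and for
conformally compact manifolds the $L^p$ spectrum is known to contain an open
set when $p\neq 2$ \cite{CR}. Here, instead, the metric is periodic, under a
group to which Floquet theory does not apply. The closest earlier results
concern \emph{real} $\la\leq b$. Ancona \cite{An} proved that the Green kernel
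$G_\la$ of $\cL-\la$ is almost multiplicative along geodesics when $\la<b$.
For symmetric random walks on hyperbolic groups, Gou\"ezel \cite{Go},
following his work with Lalley \cite{GL}, extended these inequalities to the
bottom of the spectrum and proved a local limit theorem. Ledrappier and Lim
\cite{LL} did the same on $M$: the heat kernel satisfies
$h_t(x,y)\sim C(x,y)\,t^{-3/2}\e^{-bt}$. These theorems come from the leading
behaviour of $\partial_\la G_\la$ as $\la\uparrow b$ through Tauberian
arguments, and they do not determine the nature of the spectrum. On free groups
the Green function is algebraic, so that much more can be said \cite{La}.

To describe our results, write
\begin{equation}\label{f: split}
G_\la=G^0_\la+g_\la,\qquad
G^0_\la:=\int_0^1\e^{\la t}h_t\wrt t,\qquad
g_\la:=\int_1^\infty\e^{\la t}h_t\wrt t .
\end{equation}
The first summand is entire in $\la$. Our main results,
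Theorems~\ref{t: main} and~\ref{t: CS}, give the following.
\begin{itemize}
\item[(i)] The function $\zeta\mapsto g_{b-\zeta^2}(x,y)$ extends
holomorphically to a disc $|\zeta|<\vep$ that does not depend on $x$ and $y$.
\item[(ii)] The spectrum of $\cL$ contains $[b,b+\vep^2)$ and is purely
absolutely continuous there. The spectral density is
$\pi^{-1}\sqrt{\la-b}\,\Phi_\la(x,y)$, where the ``spherical functions''
$\Phi_\la$ are holomorphic in $\la$ near $b$.
\item[(iii)] The function $t^{3/2}\e^{bt}h_t(x,y)$ has a complete asymptotic
expansion in powers of $1/t$.
\item[(iv)] Every $L^p$ spectral multiplier of $\cL$, $p\neq2$, extends to a
bounded holomorphic function in the disc $|\la-b|<c\,(1/p-1/2)^2$. The order of
this radius is optimal.
\end{itemize}
No pinching of the curvature is assumed. By (iv), smoothness of $m$ alone can
never guarantee that $m(\cL)$ maps $X^k(M)$ to $L^1(M)$.

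The proof starts from the resolvent identity
$\partial_\la G_\la=G_\la*G_\la$. The idea of splitting this convolution along
a geodesic and analysing the pieces by a transfer operator is due to
\cite{GL}; see also \cite{Go,LL}. The new point is to read the identity as a
closed differential equation for $\ell=\log g_\la$, in a space of
\emph{complex} kernels whose mixed derivative decays like
$\e^{-\al d(x,y)}$. We show that its right hand side is a meromorphic function
of $\ell$, and we remove the pole by a change of time. The resulting vector
field is unbounded, but it loses only one factor $d(x,y)$. This is the loss
allowed by the abstract Cauchy--Kovalevskaya scheme \cite{Nir,Nis}, so the
solution is holomorphic in the new time. From \cite{LL} and \cite{Go} we use
only the finiteness of $G_b$ and the strong form of Ancona's inequalities.

Section~\ref{s: background} contains the geometric preliminaries and the
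properties of the Green kernel that we need. The transfer operator is studied
in Section~\ref{s: transfer} and the vector field in Section~\ref{s: field}.
In Section~\ref{s: main} we solve the equation and prove (i)--(iii).
Section~\ref{s: multipliers} deals with multipliers, and
Section~\ref{s: groups} with hyperbolic groups.

The letters $C$ and $c$ stand for positive constants whose value may change
between occurrences, and $A\asymp B$ means that $cB\leq A\leq CB$. The operator
norm on $L^p$ is written $\opnorm{\cdot}{p}$.

\section{Background on hyperbolic spaces and Green kernels}
\label{s: background}

In order to cover groups as well, we work in a slightly wider setting.

\begin{standing}\label{sa}
The manifold $M$ is a complete, connected, Gromov hyperbolic Riemannian
manifold. A group $\Ga$ of isometries acts on $M$ freely, properly
discontinuously and cocompactly. The group is nonelementary, so that the
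boundary $\partial M$ has at least three points and none of them is fixed by
$\Ga$. Finally, $\mu$ is a nonzero $\Ga$-invariant Radon measure on $M$.
\end{standing}

Set $(x|y)_w:=\frac12\bigl(d(x,w)+d(y,w)-d(x,y)\bigr)$, so that
$d(x,z)=(y|z)_x+(x|y)_z$. Hyperbolicity means that, for some $\de\geq0$,
\begin{equation}\label{f: hyp}
(x|y)_w\geq\min\{(x|z)_w,(y|z)_w\}-\de\qquad\forall x,y,z,w\in M .
\end{equation}
We fix $o$ in $M$, write $|z|:=d(o,z)$ and $|\ga|:=|\ga o|$, and choose $D$ so
that every point is within distance $D$ of $\Ga o$.

\begin{lemma}\label{l: geometry}
For every sufficiently small $a>0$ there is a constant $C_0$ with the
following properties. Let $\si:[0,d(x,y)]\to M$ be a unit speed minimising
geodesic from $x$ to $y$.
\begin{enumerate}
\item[(i)] For all $z$ we have
$0\leq d\bigl(z,\si((y|z)_x)\bigr)-(x|y)_z\leq2\de$.
\item[(ii)] For $0\leq t\leq d(x,y)$ the set $\{z:|(y|z)_x-t|\leq C_0\}$ is
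unbounded.
\item[(iii)] There is a Lipschitz function $\tau_{x,y}:M\to[0,d(x,y)]$ such that
\[
|\tau_{x,y}(z)-(y|z)_x|\leq C_0,\qquad
|\nabla\tau_{x,y}(z)|\leq C_0\,\e^{-a(x|y)_z}\quad\text{a.e.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $w=\si((y|z)_x)$, then $(x|y)_w=0$, and both $(x|z)_w$ and $(y|z)_w$ equal
half of the quantity in (i). So (i) follows from \eqref{f: hyp}.

To prove (ii), fix once and for all three sequences converging to distinct
points of $\partial M$. Set $w:=\si(t)$, and translate the sequences by an
element $\ga$ with $d(\ga o,w)\leq D$. We obtain triples of points tending to
infinity whose mutual products at $w$ are at most a fixed constant $C$. By
\eqref{f: hyp}, in each triple at most one point $z$ has $(x|z)_w>C+\de$, and at
most one has $(y|z)_w>C+\de$. A remaining point satisfies
$|(y|z)_x-t|=|(y|z)_w-(x|z)_w|\leq C+\de$.

Finally, let $d_x$ be the distance with length element
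$\e^{-ad(x,\cdot)}\wrt s$. By \cite[Lemma~4.10]{BHK}, if $a$ is small, then
$d_x(y,z)\asymp\e^{-a(y|z)_x}\min\{1,d(y,z)\}$, with constants depending only
on $a$ and $\de$. Hence
$d_x(y,z)+\e^{-ad(x,y)}\asymp\e^{-a(y|z)_x}$. Since
$|\nabla_zd_x(y,z)|\leq\e^{-ad(x,z)}$, the function
$-a^{-1}\log\bigl(d_x(y,\cdot)+\e^{-ad(x,y)}\bigr)$, truncated at $0$ and at
$d(x,y)$, satisfies (iii).
\end{proof}

\begin{definition}
A \emph{kernel} is a symmetric function $\ell:M\times M\to\BC$ that is
invariant under the diagonal action of $\Ga$, is of class $C^1$, and has a
continuous mixed derivative $\nabla_x\nabla_y\ell$. For $\al>0$ we denote by
$\cB_\al$ the Banach space of kernels for which
\[
\norm{\ell}{\al}:=\sup_x|\ell(x,x)|+\sup_{x,y}|\nabla_x\ell(x,y)|
+\sup_{x,y}\e^{\al d(x,y)}|\nabla_x\nabla_y\ell(x,y)|<\infty .
\]
\end{definition}

Note that $\norm{\ell}{\al}$ increases with $\al$.

\begin{lemma}\label{l: elementary}
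If $F$ is locally Lipschitz and $|\nabla F|\leq\e^{-\al d(x,\cdot)}$ a.e., then
\begin{equation}\label{f: holder}
|F(y)-F(z)|\leq(2/\al)\,\e^{-\al(y|z)_x}.
\end{equation}
If $\norm{\ell}{\al}\leq1$, then
\begin{align}
|\ell(x,y)|&\leq1+d(x,y),\label{f: E1}\\
|\nabla_x\ell(x,y)-\nabla_x\ell(x,z)|&\leq(2/\al)\,\e^{-\al(y|z)_x},
\label{f: E2}\\
|\ell(x,z)-\ell(x,w)-\ell(w,z)|&\leq1+\al^{-2}\e^{2\al(x|z)_w}.\label{f: E3}
\end{align}
\end{lemma}

\begin{proof}
By the triangle inequality, the point at distance $t$ from $y$ on a minimising
geodesic from $y$ to $z$ is at distance at least $(y|z)_x+|t-(x|z)_y|$ from
$x$. Integration in $t$ gives \eqref{f: holder} and \eqref{f: E2}. The bound
\eqref{f: E1} is clear. For \eqref{f: E3}, let $x_s$ and $z_t$ be unit speed
minimising geodesics from $w$ to $x$ and to $z$. Then
$d(x_s,z_t)\geq s+t-2(x|z)_w$, and we integrate
$\partial_s\partial_t\ell(x_s,z_t)$ in both variables.
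\end{proof}

We write $f*g(x,y):=\int_Mf(x,z)\,g(z,y)\wrt\mu(z)$. The next definition lists
all that we shall use about the Green kernel.

\begin{definition}\label{d: green}
Let $b>0$. A \emph{Green family} is a family $\{g_\la:0\leq\la\leq b\}$ of
strictly positive kernels, depending continuously on $\la$ in
$C^2_{\rm loc}(M\times M)$, such that:
\begin{enumerate}
\item[(G1)] the kernels $\ell_\la:=\log g_\la$ are bounded in $\cB_{\al_0}$ for
some $\al_0>0$;
\item[(G2)] the function $\la\mapsto g_\la(x,y)$ is of class $C^1$ on $[0,b)$,
and there
\[
\partial_\la g_\la=g_\la*g_\la+\kappa\,g_\la-r_\la .
\]
Here $\kappa$ is a constant and $r_\la$ is a kernel, entire in $\la$, whose
derivatives of order at most two are bounded by $C\e^{-c\,d(x,y)^2}$ for
$|\la-b|\leq1$;
\item[(G3)] the function $\la\mapsto g_\la(o,o)$ has no holomorphic extension
to a neighbourhood of $b$.
\end{enumerate}
\end{definition}

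We say that $M$ is a \emph{negatively curved covering} if it is the universal
cover of a closed Riemannian manifold, of dimension at least two, with negative
sectional curvature. In this case $\Ga$ is the deck group, $\mu$ is the
Riemannian measure, and $b$ is the bottom of the $L^2$ spectrum of $\cL$. The
Standing assumptions~\ref{sa} hold, $b>0$, and $M$ has bounded geometry of
every order. We shall use the following result of Ledrappier and Lim
\cite[Sections~2 and~3]{LL}.

\begin{theorem}\label{t: LL}
Let $M$ be a negatively curved covering. Then $G_b$ is finite off the diagonal,
and there are positive constants $C$, $R$ and $\al_0$ such that
\begin{equation}\label{f: ancona}
\Bigl|\frac{G_\la(x,y)\,G_\la(x',y')}{G_\la(x',y)\,G_\la(x,y')}-1\Bigr|
\leq C\,\e^{-\al_0d(x,y)}
\end{equation}
whenever $0\leq\la\leq b$, $d(x,y)\geq R$, $d(x,x')\leq1$ and $d(y,y')\leq1$.
\end{theorem}

\begin{proposition}\label{p: green}
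On a negatively curved covering the kernels $g_\la$ in \eqref{f: split} form a
Green family.
\end{proposition}

\begin{proof}
By Theorem~\ref{t: LL} and the local parabolic Harnack inequality, $g_b$ is
locally bounded. Moreover $0<g_\la\leq g_b$ and
$(\cL_x+\cL_y-2\la)g_\la=2\e^\la h_1$. By dominated convergence and elliptic
regularity, $g_\la$ depends continuously on $\la$ in $C^2_{\rm loc}$.

We prove (G1). By cocompactness it suffices to consider large $d(x,y)$. The
Harnack inequality and interior estimates give $|\nabla_x\log G_\la|\leq C$,
$|\nabla_x\nabla_yG_\la|\leq CG_\la$ and $G_\la\geq c\,\e^{-Cd(x,y)}$. On
$B(x,1)\times B(y,1)$ the function
\[
(x',y')\mapsto G_\la(x,y)\,G_\la(x',y')-G_\la(x',y)\,G_\la(x,y')
\]
is annihilated by $\cL-\la$ in each variable. By \eqref{f: ancona} it is bounded
by $C\e^{-\al_0d(x,y)}G_\la(x,y)^2$. Interior estimates give the same bound for
its mixed derivative at $(x,y)$, which equals
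$G_\la^2\,\nabla_x\nabla_y\log G_\la$. Thus $\log G_\la$ satisfies the required
bounds. By the Gaussian estimates for $h_t$ and its derivatives for $t\leq2$
\cite{CLY}, the quotient $G^0_\la/G_\la$, its gradient and its mixed derivative
are $O(\e^{-c\,d(x,y)^2})$. Since $g_\la=G_\la\,(1-G_\la^0/G_\la)$, (G1)
follows.

Next, $g_\la*g_\la=\int_2^\infty(t-2)\,\e^{\la t}h_t\wrt t$ by the semigroup
law. Hence (G2) holds with $\kappa=2$ and
$r_\la=\int_1^2(2-t)\,\e^{\la t}h_t\wrt t$.

Finally, $t^{-1}\log h_t(o,o)\to-b$ as $t\to\infty$ \cite[Chapter~10]{Gr}. By
Landau's theorem, the Laplace transform of a positive function is singular at
its abscissa of convergence. This proves (G3).
\end{proof}

Until the end of the proof of Theorem~\ref{t: continuation} we fix a Green
family, and a number $a$ in $(0,\al_0/3]$ for which Lemma~\ref{l: geometry}
holds. Observe that
\begin{equation}\label{f: continuity}
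\la\mapsto\ell_\la\ \text{ is continuous from $[0,b]$ to $\cB_{2a}$.}
\end{equation}
Indeed, by cocompactness $\ell_\la$ and its derivatives depend continuously on
$\la$, uniformly on $\{d(x,y)\leq R\}$. On the complement,
$\e^{2ad(x,y)}|\nabla_x\nabla_y\ell_\la|\leq C\e^{-aR}$. Also, by \eqref{f: E2},
$\nabla_x\ell_\la(x,y)$ changes by at most $C\e^{-aR}$ if $y$ is replaced by the
point at distance $R$ from $x$ on a minimising geodesic to $y$.

\section{A transfer operator}\label{s: transfer}

For $\ell$ in $\cB_a$ set $w_\ell(z):=\e^{2\ell(o,z)}$. In this section we
continue the integral $\int Fw_\ell\wrt\mu$ meromorphically in $\ell$. The test
function $F$ will belong to the Banach algebra $\cH$ of locally Lipschitz
functions on $M$ such that
\[
\norm{F}{\cH}:=\norm{F}{\infty}+\norm{\e^{a|\cdot|}\nabla F}{\infty}<\infty .
\]
By \eqref{f: holder} and the Arzel\`a--Ascoli theorem, closed balls of $\cH$
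are compact in the uniform norm.

Set $T:=4C_0+2$, and define
\[
\theta_*(z):=(T+D+1-|z|)_+,\qquad
\theta_\ga:=\e^{-|\ga|^2}\bigl(2\tau_{o,\ga o}-|\ga|-2C_0-1\bigr)_+
\quad(\ga\in\Ga).
\]
Since $|z|-|\ga^{-1}z|=2(\ga o|z)_o-|\ga|$, Lemma~\ref{l: geometry}~(iii) gives
\begin{equation}\label{f: support}
\theta_\ga(\ga z)=0\ \text{ if }|\ga z|\leq|z|+1,\qquad
\theta_\ga(\ga z)\geq\e^{-|\ga|^2}\ \text{ if }|\ga z|\geq|z|+T .
\end{equation}
It also gives $\norm{\theta_\ga}{\cH}\leq C\e^{-|\ga|^2+C|\ga|}$, because
$(o|\ga o)_z\geq|z|-|\ga|$. As $\Ga$ grows at most exponentially,
$\Theta:=\theta_*+\sum_\ga\theta_\ga$ belongs to $\cH$.

The function $\Theta$ is bounded away from $0$. This is clear where
$|z|\leq T+D$. Otherwise, choose $\ga o$ within distance $D$ of the point at
distance $T+D$ from $o$ on a minimising geodesic to $z$. Then $|\ga|\leq T+2D$
and $|\ga^{-1}z|\leq|z|-T$, and \eqref{f: support} applies. Thus
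$\chi_*:=\theta_*/\Theta$ and $\chi_\ga:=\theta_\ga/\Theta$ form a partition of
unity in $\cH$. Define
\begin{equation}\label{f: T}
\cT_\ell F(z):=\sum_{\ga\in\Ga}\frac{w_\ell(\ga z)}{w_\ell(z)}\,
\chi_\ga(\ga z)\,F(\ga z),\qquad
\Lambda_\ell F:=\int_M\chi_*\,F\,w_\ell\wrt\mu .
\end{equation}
The quotient in \eqref{f: T} is the exponential of
$2\ell(\ga^{-1}o,z)-2\ell(o,z)$. This function is bounded by
$2\norm{\ell}{a}|\ga|$, and by \eqref{f: E2} its gradient is bounded by
$C\norm{\ell}{a}\e^{a|\ga|-a|z|}$. Also
$\norm{F\circ\ga}{\cH}\leq\e^{a|\ga|}\norm{F}{\cH}$. Hence the series converges
in the operator norm on $\cH$, uniformly for $\ell$ in bounded sets, and
$\cT_\ell$ and $\Lambda_\ell$ depend holomorphically on $\ell\in\cB_a$.

Both operators act on bounded Borel functions as well. Since $\mu$ is
invariant,
\begin{equation}\label{f: renewal}
\int_MF\,w_\ell\wrt\mu=\Lambda_\ell F+\int_M(\cT_\ell F)\,w_\ell\wrt\mu
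\end{equation}
whenever $Fw_\ell$ is integrable.

The next lemma is of Ruelle--Perron--Frobenius type; compare \cite{Ru}.

\begin{lemma}\label{l: PF}
The spectral radius $\vr$ of $\cT:=\cT_{\ell_b}$ on $\cH$ is positive, and is
an isolated, algebraically simple eigenvalue. It has an eigenfunction
$f_0\asymp1$, and its spectral projection $\Pi$ preserves nonnegative
functions. Furthermore, if $F\in\cH$ is nonnegative and does not tend to $0$ at
infinity, then $\inf\cT F>0$.
\end{lemma}

\begin{proof}
We begin with the last assertion. Suppose that $\cT F(z_i)\to0$. Since
$\nabla F$ tends to $0$ at infinity, there are $\ga_n$ with
$|\ga_n|\to\infty$ and $\liminf F(\ga_no)>0$. We may assume that
$z_i\to\xi\in M\cup\partial M$ and $\ga_n^{-1}o\to\xi'\in\partial M$. Replacing
$\ga_n$ by $\ga_n\ga$, with $\ga$ fixed, changes $\xi'$ into $\ga^{-1}\xi'$ and
does not change the lower limit. So we may also assume that $\xi'\neq\xi$. Then
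$(\ga_n^{-1}o|z_i)_o\leq C$ for all $n$ and $i$, whence
\[
|\ga_nz_i|-|z_i|\geq|\ga_n|-2C,\qquad(\ga_nz_i|\ga_no)_o\geq|\ga_n|-C .
\]
Fix a large $n$. By \eqref{f: holder} and \eqref{f: support}, the term of index
$\ga_n$ in $\cT F(z_i)$ has a positive lower bound independent of $i$. This is
a contradiction.

In particular $\vr_0:=\lim\norm{\cT^n1}{\infty}^{1/n}$ is positive. By
differentiating \eqref{f: T} and using \eqref{f: support} we get
\[
\e^{a|\cdot|}|\nabla\cT F|\leq
\e^{-a}\,\cT\bigl(\e^{a|\cdot|}|\nabla F|\bigr)+C\norm{F}{\infty}.
\]
By iteration,
$\norm{\cT^nF}{\cH}\leq\e^{-an}\norm{\cT^n1}{\infty}\norm{F}{\cH}
+C_n\norm{F}{\infty}$. Hennion's theorem \cite{He} states that inequalities
$\norm{\cT^nF}{\cH}\leq c_n\norm{F}{\cH}+C_n\norm{F}{\infty}$, together with
the compactness of the unit ball of $\cH$ in the uniform norm, bound the
essential spectral radius by $\liminf c_n^{1/n}$. Here this bound is
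$\e^{-a}\vr_0$. Clearly $\vr\geq\vr_0$, and every eigenvalue has modulus at
most $\vr_0$. Therefore $\vr=\vr_0$, and there is an eigenvalue of modulus
$\vr$.

If $F_0$ is a corresponding eigenfunction, then $\cT^n1\geq c\,\vr^n|F_0|$.
Hence $(t-\cT)^{-1}1$ is unbounded as $t\downarrow\vr$, so it has a pole at
$\vr$. Its leading Laurent coefficient is a nonzero nonnegative eigenfunction
$f_0$ with eigenvalue $\vr$.

Suppose that $F\in\cH$ tends to $0$ at infinity. By
Lemma~\ref{l: geometry}~(ii), for each $z$ there are points $z'$ tending to
infinity with $(z|z')_o\geq|z|-C_0$. So $|F(z)|\leq C\e^{-a|z|}$ by
\eqref{f: holder}, and $|\cT^nF|\leq C\e^{-an}\cT^n1$ by \eqref{f: support}.
Thus $F$ cannot be an eigenfunction with eigenvalue $\vr$. By the first part of
the proof, every nonzero nonnegative eigenfunction with eigenvalue $\vr$ has a
positive infimum. In particular $f_0\asymp1$.

If $F$ is a real eigenfunction with eigenvalue $\vr$ and $t=\inf F/f_0$, then
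$F-tf_0$ is nonnegative with infimum $0$, so it vanishes. There is no Jordan
block, because $f_0\asymp1$ makes the operators $\vr^{-n}\cT^n$ uniformly
bounded in the uniform norm. Finally,
$\Pi=\lim_{t\downarrow\vr}(t-\vr)(t-\cT)^{-1}$ preserves nonnegative functions.
\end{proof}

\begin{proposition}\label{p: pole}
There are a ball $\cU=\{\ell\in\cB_a:\norm{\ell-\ell_b}{a}<\vep_0\}$, with
$\vep_0\leq1$, and bounded holomorphic maps $\ell\mapsto P(\ell)\in\BC$ and
$\ell\mapsto A_\ell\in\cH^*$ on $\cU$, with the following properties.
\begin{enumerate}
\item[(i)] If $\ell$ is real, then $P(\ell)$ is real, and $w_\ell$ is
integrable if and only if $P(\ell)>0$. In that case
$\int w_\ell\wrt\mu\asymp1/P(\ell)$.
\item[(ii)] For $R\geq1$ we have $\int_{B(o,R)}g_b(o,z)^2\wrt\mu(z)\leq CR$.
\item[(iii)] If $w_\ell$ is integrable, then
$A_\ell F=P(\ell)\int Fw_\ell\wrt\mu$ for all $F$ in $\cH$.
\item[(iv)] If $P(\ell_b)=0$, then $A_{\ell_b}$ is a positive functional.
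Moreover, for each $K$ there is $c>0$ such that $A_{\ell_b}F\geq c$ whenever
$F\geq0$, $\norm{F}{\cH}\leq K$ and $\limsup_{z\to\infty}F(z)\geq1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By analytic perturbation theory \cite{K}, if $\vep_0$ is small, then
$\cT_\ell$ has a unique eigenvalue $\vr(\ell)$ near $\vr$. It is simple, and
both $\vr(\ell)$ and its spectral projection $\Pi_\ell$ are holomorphic in
$\ell$. Set $P(\ell):=1-\vr(\ell)$.

Let $\ell$ be real. Then $\vr(\ell)$ and $f_\ell:=\Pi_\ell f_0$ are real, and
$f_\ell\asymp1$ if $\vep_0$ is small. If $w_\ell$ is integrable, then
\eqref{f: renewal} gives
$P(\ell)\int f_\ell w_\ell\wrt\mu=\Lambda_\ell f_\ell\asymp1$. On the other
hand, $\cT_\ell^n\One_{B(o,n)}=0$ by \eqref{f: support}. Iterating
\eqref{f: renewal}, we obtain
\begin{equation}\label{f: balls}
\int_{B(o,n)}w_\ell\wrt\mu\leq\sum_{i<n}\Lambda_\ell\cT_\ell^i1
\leq C\sum_{i<n}\vr(\ell)^i .
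\end{equation}
This proves (i). For $\la<b$ the function $w_{\ell_\la}=g_\la(o,\cdot)^2$ is
integrable, by (G2). Hence $\vr\leq1$, by (i) and \eqref{f: continuity}, and
(ii) follows from \eqref{f: balls}.

Since $\vr\leq1$, the number $1$ is not in the spectrum of $\cT-\vr\Pi$. After
shrinking $\cU$, the operator
\[
B_\ell:=\Pi_\ell+P(\ell)\bigl(\cI-\cT_\ell+\vr(\ell)\Pi_\ell\bigr)^{-1}
(\cI-\Pi_\ell)
\]
is bounded and holomorphic on $\cU$. It satisfies
$(\cI-\cT_\ell)B_\ell=P(\ell)\,\cI$. Set $A_\ell:=\Lambda_\ell B_\ell$. Then
(iii) is \eqref{f: renewal} applied to $B_\ell F$.

If $P(\ell_b)=0$, then $A_{\ell_b}=\Lambda_{\ell_b}\Pi$. This functional is
positive, hence continuous in the uniform norm, and $A_{\ell_b}1>0$. For $F$ as
in (iv), Lemma~\ref{l: PF} gives
$A_{\ell_b}F=A_{\ell_b}\cT F\geq(A_{\ell_b}1)\inf\cT F>0$. These functions $F$
form a compact set in the uniform norm, and (iv) follows.
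\end{proof}

\section{The vector field}\label{s: field}

Dividing the equation in (G2) by $g_\la$ produces the nonlinear term
$\e^{-\ell}(\e^\ell*\e^\ell)$. We now show that its product with $P(\ell)$
extends holomorphically to $\cU$, and we estimate the extension.

\begin{proposition}\label{p: field}
To each $\ell$ in $\cU$ one can associate a kernel $V(\ell)$ with the following
properties.
\begin{enumerate}
\item[(i)] The values of $V(\ell)$, $\nabla_xV(\ell)$ and
$\nabla_x\nabla_yV(\ell)$ at each point are holomorphic in $\ell$. If $w_\ell$
is integrable, then $V(\ell)=P(\ell)\,\e^{-\ell}(\e^\ell*\e^\ell)$.
\item[(ii)] There is a constant $C$ such that, if $a\leq\al\leq2a$ and
$\norm{\ell-\ell_b}{\al}<\vep_0$, then, with $N=d(x,y)$,
\[
|V(\ell)|\leq C(1+N),\quad|\nabla_xV(\ell)|\leq C,\quad
|\nabla_x\nabla_yV(\ell)|\leq C(1+N)\,\e^{-\al N}.
\]
\item[(iii)] If $P(\ell_b)=0$, then $V(\ell_b)(x,y)\asymp1+d(x,y)$.
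\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x$ and $y$, and set
\begin{gather*}
E(z):=\e^{\ell(x,z)+\ell(z,y)-\ell(x,y)},\qquad
q:=\nabla_x\nabla_y\ell(x,y),\\
u(z):=\nabla_x\ell(x,z)-\nabla_x\ell(x,y),\qquad
v(z):=\nabla_y\ell(z,y)-\nabla_y\ell(x,y).
\end{gather*}
Then $\e^{-\ell}(\e^\ell*\e^\ell)(x,y)=\int E\wrt\mu$ whenever the integral
converges, and
\begin{equation}\label{f: derivatives}
\nabla_xE=uE,\qquad\nabla_yE=vE,\qquad\nabla_x\nabla_yE=(u\otimes v-q)E .
\end{equation}

We split $M$ according to the place where $z$ branches off a minimising
geodesic $\si$ from $x$ to $y$. For each integer $j$ with
$0\leq j\leq\lceil N\rceil$, set
\[
\phi_j:=(1-|\tau_{x,y}-j|)_+,\qquad U_j:=\{z:|\tau_{x,y}(z)-j|<2\},
\]
and choose $o_j=\ga_jo$ within distance $D$ of $\si(\min\{j,N\})$. The
functions $\phi_j$ sum to $1$. Let $z\in U_j$ and $r:=d(o_j,z)$. By
Lemma~\ref{l: geometry}~(i) and~(iii), up to uniformly bounded errors,
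\begin{equation}\label{f: tripod}
\begin{gathered}
(y|z)_x=j,\qquad(x|z)_y=N-j,\qquad(x|y)_z=r,\\
d(x,z)=j+r,\qquad d(y,z)=N-j+r .
\end{gathered}
\end{equation}
Consequently $(x|z)_{o_j}$, $(y|z)_{o_j}$ and $(x|y)_{o_j}$ are uniformly
bounded, and $(x|o_j)_z$ and $(y|o_j)_z$ are at least $r-C$.

Consider the submultiplicative norm
\[
\norm{F}{(j)}:=\norm{F}{L^\infty(U_j)}
+\norm{\e^{ad(o_j,\cdot)}\nabla F}{L^\infty(U_j)},
\]
and the function $H_j(z):=\ell(x,z)+\ell(z,y)-\ell(x,y)-2\ell(o_j,z)$. We claim
that, for $a\leq\al\leq2a$,
\begin{equation}\label{f: pieces}
\begin{gathered}
\norm{\phi_j}{(j)}\leq C,\qquad\norm{H_j}{(j)}\leq C\norm{\ell}{a},\\
\norm{u}{(j)}\leq C\norm{\ell}{\al}\,\e^{-\al j},\qquad
\norm{v}{(j)}\leq C\norm{\ell}{\al}\,\e^{-\al(N-j)}.
\end{gathered}
\end{equation}
The first bound follows from Lemma~\ref{l: geometry}~(iii) and
\eqref{f: tripod}. The function $H_j$ is bounded on $U_j$ by three applications
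of \eqref{f: E3} with $w=o_j$. Its gradient is the sum of
$\nabla_z\ell(z,x)-\nabla_z\ell(z,o_j)$ and
$\nabla_z\ell(z,y)-\nabla_z\ell(z,o_j)$, and by \eqref{f: E2} both are at most
$C\norm{\ell}{a}\e^{-ar}$. Again by \eqref{f: E2},
$|u|\leq C\norm{\ell}{\al}\e^{-\al j}$, while
\[
|\nabla_zu|\leq\norm{\ell}{\al}\,\e^{-\al d(x,z)}
\leq C\norm{\ell}{\al}\,\e^{-\al j}\e^{-ar}.
\]
The argument for $v$ is symmetric, and the claim is proved.

Let $F$ be one of $1$, $u$, $v$ and $u\otimes v-q$. Since $\phi_j$ is supported
in $U_j$, the components of $(\phi_jF\e^{H_j})\circ\ga_j$ belong to $\cH$. We
may therefore define
\begin{equation}\label{f: VF}
V_F(\ell)(x,y):=\sum_jA_\ell\bigl((\phi_jF\e^{H_j})\circ\ga_j\bigr).
\end{equation}
This is holomorphic in $\ell\in\cU$, because $H_j$, $u$, $v$ and $q$ are linear
in $\ell$. Under the hypothesis of (ii), the bounds \eqref{f: pieces} show that
the $j$th term is at most $C$, $C\e^{-\al j}$, $C\e^{-\al(N-j)}$ and
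$C\e^{-\al N}$, respectively. Summing over $j$, we find
\begin{equation}\label{f: Vbounds}
|V_1|\leq C(1+N),\qquad|V_u|+|V_v|\leq C,\qquad
|V_{u\otimes v-q}|\leq C(1+N)\,\e^{-\al N}.
\end{equation}

Set $V:=V_1$. To obtain (i) and (ii) we must check that $V(\ell)$ is a kernel
whose derivatives are $V_u$, $V_v$ and $V_{u\otimes v-q}$. Let $\cO$ be the set
of $\ell\in\cU$ for which $w_\ell$ is integrable. By
Proposition~\ref{p: pole}~(i) it equals $\{\ell:P(\operatorname{Re}\ell)>0\}$,
so it is open. It contains $\ell_\la$ for $\la<b$ close to $b$. Since
$E(\ga_jz)=\e^{H_j(\ga_jz)}w_\ell(z)$, Proposition~\ref{p: pole}~(iii) gives
\[
V_F(\ell)(x,y)=P(\ell)\int_MF\,E\wrt\mu\qquad\forall\ell\in\cO .
\]
Here $F$ is bounded and $|E|\leq C|w_\ell|$, locally uniformly in $(x,y)$. So,
for $\ell\in\cO$, the assertion follows from \eqref{f: derivatives} and
dominated convergence.

Given any $\ell\in\cU$, take a complex line through $\ell$ and a point of
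$\cO$. It meets $\cU$ in a convex plane domain, and $\cO$ in a nonempty open
subset of this domain. There the functions $V_F(\cdot)(x,y)$ are holomorphic
and, by \eqref{f: Vbounds} with $\al=a$, bounded locally uniformly in $(x,y)$.
By Vitali's theorem, continuity in $(x,y)$ propagates from the open subset to
the whole domain. By the identity theorem, so do symmetry, $\Ga$-invariance,
and the formulae that express increments of $V_1$ and $V_u$ as line integrals
of their derivatives. This proves (i) and (ii).

Finally we prove the lower bound in (iii). For $\ell=\ell_b$ the function $H_j$
is real and bounded on $U_j$. Since $A_{\ell_b}$ is positive,
\[
V(\ell_b)(x,y)\geq c\sum_jA_{\ell_b}(\phi_j\circ\ga_j),
\]
and all the terms are nonnegative. By Lemma~\ref{l: geometry}~(ii) and~(iii),
each $t$ in $[0,N]$ is within a fixed distance of an index $j$ such that
$\limsup_{z\to\infty}\phi_j(z)\geq1/2$. There are thus at least $c(1+N)$ such
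indices, and by Proposition~\ref{p: pole}~(iv) each contributes at least $c$.
\end{proof}

\section{Analytic continuation of the Green kernel}\label{s: main}

\begin{theorem}\label{t: continuation}
Suppose that the Standing assumptions~\ref{sa} hold and that $\{g_\la\}$ is a
Green family. Then there are $\vep>0$ and a holomorphic map
$\zeta\mapsto\ell^\zeta$ from the disc $\{|\zeta|<\vep\}$ to $\cB_a$ such that
\[
\ell^\zeta=\log g_{b-\zeta^2}\quad(0\leq\zeta<\vep),\qquad
-\partial_\zeta\ell^\zeta(x,y)\big|_{\zeta=0}\asymp1+d(x,y).
\]
\end{theorem}

\begin{proof}
We consider pairs $Y=(\la,\ell)$, with the norms
$\norm{Y}{\al}:=|\la|+\norm{\ell}{\al}$, and set $Y_b:=(b,\ell_b)$. We shall
solve the Cauchy problem
\begin{equation}\label{f: ODE}
\frac{\mathrm dY}{\mathrm ds}=W(Y):=
-\Bigl(P(\ell),\ V(\ell)+P(\ell)\,(\kappa-r_\la\e^{-\ell})\Bigr),
\qquad Y(0)=Y_b .
\end{equation}

\emph{Step 1: there is a holomorphic solution.} Let $\norm{\cdot}{\al}'$ be the
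weaker norm obtained by replacing the weight $\e^{\al d}$ with
$\e^{\al d}/(1+d)$, where $d=d(x,y)$. Let $a\leq\al\leq2a$. By
Proposition~\ref{p: field}~(ii), the Gaussian decay of $r_\la$ and
\eqref{f: E1},
\[
\norm{W(Y)}{\al}'\leq C\qquad\text{if }\norm{Y-Y_b}{\al}<\vep_0 .
\]
Hence, by Cauchy's inequality,
$\norm{W(Y)-W(Z)}{\al}'\leq C\norm{Y-Z}{\al}$ when $Y$ and $Z$ are within
$\vep_0/2$ of $Y_b$ in the norm $\norm{\cdot}{\al}$. The constants do not
depend on $\al$.

For $\eta>0$ and $|s|<\eta$ put $\al(s):=a\,(2-|s|/\eta)$. Then
\[
(1+d)\int_0^{|s|}\e^{-\al(t)d}\wrt t\leq(\eta+\eta/a)\,\e^{-\al(s)d}
\qquad\forall d\geq0 .
\]
Therefore, for integrals along the segment $[0,s]$,
\begin{equation}\label{f: gain}
\Bigl\Vert\int_0^sf(t)\wrt t\Bigr\Vert_{\al(s)}
\leq C\eta\sup_{t\in[0,s]}\norm{f(t)}{\al(t)}' .
\end{equation}
Consider the holomorphic maps $Y$ from $\{|s|<\eta\}$ to $\BC\times\cB_a$ such
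that $\norm{Y(s)-Y_b}{\al(s)}\leq\vep_0/2$ for all $s$. They form a complete
metric space for the distance $\sup_s\norm{Y(s)-Z(s)}{\al(s)}$. For such a map,
$s\mapsto W(Y(s))$ is locally bounded in $\BC\times\cB_a$, because $\al(s)>a$.
Its values and derivatives at each $(x,y)$ are holomorphic, so it is a
holomorphic $\BC\times\cB_a$-valued map. By \eqref{f: gain}, if $\eta$ is small,
then
\[
\cK Y(s):=Y_b+\int_0^sW(Y(t))\wrt t
\]
maps our metric space into itself and is a contraction. Its fixed point
$Y(s)=(\la(s),\ell(s))$ solves \eqref{f: ODE}.

\emph{Step 2: this solution is the Green family.} For $\la<b$ close to $b$,
Proposition~\ref{p: pole}~(i) and (G2) give
\[
0<1/P(\ell_\la)\asymp g_\la*g_\la(o,o)=\partial_\la g_\la(o,o)+O(1).
\]
The right hand side is integrable up to $b$, because $g_b(o,o)$ is finite. Thus
$s(\la):=\int_\la^b\wrt t/P(\ell_t)$ is well defined and decreases to $0$ as
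$\la\uparrow b$. Let $\la^*(s)$ be its inverse, and set
$Y^*(s):=(\la^*(s),\ell_{\la^*(s)})$. By (G2) and
Proposition~\ref{p: field}~(i), $Y^*$ satisfies \eqref{f: ODE} at each $(x,y)$
for small $s>0$. By \eqref{f: continuity}, if $\eta$ is small, then $Y^*$ is
continuous from $[0,\eta)$ to $\BC\times\cB_{2a}$ and stays within $\vep_0/2$
of $Y_b$. So $Y^*=\cK Y^*$ on $[0,\eta)$. Now \eqref{f: gain} gives
\[
\sup_{0\leq s<\eta}\norm{Y(s)-Y^*(s)}{\al(s)}
\leq C\eta\sup_{0\leq s<\eta}\norm{Y(s)-Y^*(s)}{\al(s)} ,
\]
and hence $Y=Y^*$ on $[0,\eta)$ if $\eta$ is small.

\emph{Step 3: the function $b-\la(s)$ has a double zero at $0$.} If
$\la'(0)\neq0$, then $s$ is a holomorphic function of $\la$ near $b$. So is
$g_\la(o,o)=\exp\ell(s)(o,o)$, contrary to (G3). Therefore
$P(\ell_b)=-\la'(0)=0$, and Proposition~\ref{p: field}~(iii) gives
\begin{equation}\label{f: slope}
-\ell'(0)(x,y)=V(\ell_b)(x,y)\asymp1+d(x,y).
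\end{equation}
By Taylor's formula in $\cB_a$ and \eqref{f: E1}, it follows that
$\ell(s)(o,z)\leq\ell_b(o,z)-cs|z|$ for all $z$ and all small $s>0$. By
Proposition~\ref{p: pole}~(i) and~(ii),
\[
\frac1{P(\ell(s))}\leq C\int_Mg_b(o,z)^2\,\e^{-2cs|z|}\wrt\mu(z)\leq\frac Cs .
\]
Thus $\la'(s)\leq-cs$ for small $s>0$. Hence $b-\la(s)=c_1s^2+O(s^3)$ with
$c_1>0$, and $\zeta=\sqrt{b-\la(s)}=\sqrt{c_1}\,s+\cdots$ is a holomorphic
coordinate near $0$. Set $\ell^\zeta:=\ell(s)$. The theorem follows from Step~2
and \eqref{f: slope}.
\end{proof}

Denote by $E_\la$ the spectral resolution of $\cL$.

\begin{theorem}\label{t: main}
Suppose that $M$ is a negatively curved covering. Then there are positive
constants $\vep$ and $C$ such that the following statements hold for all $x$
and $y$ in $M$, with $d=d(x,y)$.
\begin{enumerate}
\item[(i)] The function $\zeta\mapsto g_{b-\zeta^2}(x,y)$ extends from
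$[0,\vep)$ to a holomorphic function on $\{|\zeta|<\vep\}$. The extension has
the form $g_b(x,y)\,\e^{\psi}$, with $|\psi|\leq C|\zeta|(1+d)$.
\item[(ii)] The spectrum of $\cL$ contains $[b,b+\vep^2)$ and is purely
absolutely continuous there. On this interval $\wrt E_\la$ has the kernel
\[
\pi^{-1}\sqrt{\la-b}\ \Phi_\la(x,y)\wrt\la .
\]
The function $\Phi_\la(x,y)$ extends holomorphically to $\{|\la-b|<\vep^2\}$,
it satisfies $\cL_x\Phi_\la=\la\Phi_\la$, and
\begin{equation}\label{f: Phi}
\Phi_b\asymp(1+d)\,g_b,\qquad
|\Phi_\la|\leq C(1+d)\,\e^{C|\la-b|^{1/2}d}\,g_b .
\end{equation}
\item[(iii)] As $t\to\infty$ we have the asymptotic expansion
\[
h_t(x,y)\sim\e^{-bt}\,t^{-3/2}\sum_{j=0}^\infty
\frac{c_j}{t^j}\,\partial_\la^j\Phi_\la(x,y)\Big|_{\la=b},\qquad
c_j:=\frac1{\pi\,j!}\int_0^\infty s^{j+1/2}\e^{-s}\wrt s .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{p: green}, Theorem~\ref{t: continuation} applies. We shrink
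$\vep$ so that $\partial_\zeta\ell^\zeta$ is bounded in $\cB_a$. Then (i)
follows from \eqref{f: E1}.

To prove (ii), set
\[
\Phi_{b-\zeta^2}:=\frac{\exp\ell^{-\zeta}-\exp\ell^{\zeta}}{2\zeta}
=-\frac1{2\zeta}\int_{-\zeta}^{\zeta}(\partial_t\ell^t)\,\exp\ell^t\wrt t .
\]
This is an even holomorphic function of $\zeta$, hence a holomorphic function
of $\la=b-\zeta^2$. The estimates \eqref{f: Phi} follow from
Theorem~\ref{t: continuation}. Let $f_1,f_2\in C_c(M)$. For small $\zeta>0$,
\[
\bigl((\cL-b+\zeta^2)^{-1}f_1,f_2\bigr)
=\iint\bigl(G^0_{b-\zeta^2}+\exp\ell^\zeta\bigr)(x,y)\,
f_1(y)\,\overline{f_2(x)}\wrt\mu(x)\wrt\mu(y).
\]
By analytic continuation the same holds for $|\zeta|<\vep$ and
$\operatorname{Re}\zeta>0$. The right hand side is bounded there, and is
continuous up to the imaginary axis. By Stone's formula, $\wrt(E_\la f_1,f_2)$
is absolutely continuous on $[b,b+\vep^2)$. Its density is $(2\pi i)^{-1}$
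times the difference of the values at $\zeta=-i\sqrt{\la-b}$ and at
$\zeta=i\sqrt{\la-b}$. The term $G^0$ cancels, and we obtain the stated kernel.

Since $C_c(M)$ is dense in $L^2(M)$, the spectrum is purely absolutely
continuous in this interval. It fills the interval, because
$\Phi_\la(o,o)\neq0$ if $\vep$ is small. Replacing $f_2$ by $\cL f_2$, with
$f_2$ smooth, shows that $\cL_x\Phi_\la=\la\Phi_\la$ on the interval, hence on
the disc.

Finally, put $b':=b+\vep^2/2$. For $t\geq2$ the kernel of
$\e^{-t\cL}\One_{[b',\infty)}(\cL)$ is bounded by
$\e^{-b'(t-2)}\norm{h_1(x,\cdot)}{2}\norm{h_1(y,\cdot)}{2}$. Hence
\[
h_t(x,y)=\frac1\pi\int_b^{b'}\e^{-t\la}\sqrt{\la-b}\ \Phi_\la(x,y)\wrt\la
+O(\e^{-b't}),
\]
and (iii) is Watson's lemma.
\end{proof}

The first term in (iii) is the local limit theorem of \cite{LL}, which was not
used in the proof.

\section{Spectral multipliers and Hardy-type spaces}\label{s: multipliers}

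\begin{theorem}\label{t: CS}
Suppose that $M$ is a negatively curved covering. Then there is $c>0$ with the
following property. Let $1\leq p<\infty$, $p\neq2$, and set
\[
\mathbf D_p:=\bigl\{\la\in\BC:|\la-b|<c\,(1/p-1/2)^2\bigr\}.
\]
If $m$ is a bounded Borel function and $m(\cL)$ is bounded on $L^p(M)$, then
$m$ agrees almost everywhere on $\mathbf D_p\cap[b,\infty)$ with a function
$m^*$ that is holomorphic in $\mathbf D_p$, and
\[
\sup_{\mathbf D_p}|m^*|\leq\opnorm{m(\cL)}{p}.
\]
\end{theorem}

\begin{proof}
First we show that $g_b$ decays exponentially. For $b<\la<b+\vep^2$ the kernel
$\Phi_\la$ is positive semidefinite, by Theorem~\ref{t: main}~(ii). So is its
limit $\Phi_b$. Hence $\Phi_b(x,y)\leq\sup_z\Phi_b(z,z)<\infty$, and
$g_b\leq C/(1+d)$ by \eqref{f: Phi}. By \eqref{f: E3},
$g_b(x,z)\leq C_1\,g_b(x,w)\,g_b(w,z)$ when $w$ lies on a minimising geodesic
from $x$ to $z$. Choose $R$ so that $C_1g_b\leq1/2$ at distance $R$, and cut
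the geodesic into pieces of length $R$. We obtain $g_b\leq C\e^{-c_0d}$ for
some $c_0>0$.

By duality we may assume that $p<2$. Let $q$ be the conjugate exponent, so that
$1-2/q=2(1/p-1/2)$. Fix a nonzero nonnegative $\psi$ in $C_c(M)$, and set
\[
\varphi_\la(x):=\int_M\Phi_\la(x,y)\,\psi(y)\wrt\mu(y).
\]
If $c$ is small enough, independently of $p$, then \eqref{f: Phi} and the decay
of $g_b$ give
\[
|\varphi_\la(x)|\leq C(1+|x|)\,\e^{-c_0(1/p-1/2)|x|}\,g_b(o,x)^{2/q}
\qquad\forall\la\in\mathbf D_p .
\]
The right hand side is in $L^q(M)$, by Proposition~\ref{p: pole}~(ii). Thus,
for $f$ in $L^p(M)$, the transform
\[
\widetilde f(\la):=\int_Mf\,\varphi_\la\wrt\mu
\]
is holomorphic in $\mathbf D_p$, and
$\sup_{\mathbf D_p}|\widetilde f|\leq C_p\norm{f}{p}$. Since
$\widetilde\psi(b)>0$, we may choose $c$ so that $\widetilde\psi$ has no zeros
in $\mathbf D_p$.

By Theorem~\ref{t: main}~(ii), on $\mathbf D_p\cap[b,\infty)$ we have
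\[
\wrt(E_\la f,\psi)=\pi^{-1}\sqrt{\la-b}\ \widetilde f(\la)\wrt\la
\]
for $f$ in $C_c(M)$. By density this holds for all $f$ in
$L^p(M)\cap L^2(M)$. Applying it to $f$ and to $m(\cL)f$, we find that
$(m(\cL)f)^\sim=m\,\widetilde f$ almost everywhere on that interval.

Set $m^*:=(m(\cL)\psi)^\sim/\widetilde\psi$. This function is holomorphic in
$\mathbf D_p$ and agrees almost everywhere with $m$ on the interval. By the
identity theorem, $(m(\cL)f)^\sim=m^*\widetilde f$ throughout $\mathbf D_p$.
Hence $\varphi_\la$ is a nonzero eigenfunction in $L^q(M)$ of the transpose of
$m(\cL)$, with eigenvalue $m^*(\la)$. The norm estimate follows.
\end{proof}

\begin{remark}
The order of the radius of $\mathbf D_p$ cannot be improved on any $M$.
Differentiating $\norm{\e^{-t\cL}f}{p}^p$ gives the well known bound
$\opnorm{\e^{-t\cL}}{p}\leq\e^{-4b(p-1)t/p^2}$. So $(\cL-\la)^{-1}$ is bounded on
$L^p(M)$ for real $\la<b-4b\,(1/p-1/2)^2$. We do not determine the largest
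domain to which all $L^p$ multipliers extend, nor the nature of the spectrum
beyond $b+\vep^2$.
\end{remark}

Recall from \cite{MMV3} that an admissible $X^k$-atom is a function $A$,
supported in a ball $B$ of radius at most a fixed $s_0$, such that
$\norm{A}{2}\leq\mu(B)^{-1/2}$ and $A$ is orthogonal to all functions $v$ for
which $\cL^kv$ is constant near $\overline B$.

\begin{corollary}
Suppose that $M$ is a negatively curved covering and that $m$ is a bounded
Borel function. Assume that $m(\cL)$ is of weak type $1$, or that for some $k$
it maps the admissible $X^k$-atoms into a bounded subset of $L^1(M)$. Then $m$
agrees almost everywhere on $\mathbf D_1\cap[b,\infty)$ with a function
holomorphic in $\mathbf D_1$.
\end{corollary}

\begin{proof}
In the second case, by \cite[Section~6]{MMV3}, $m(\cL)$ extends to a bounded
operator from $X^k(M)$ to $L^1(M)$ that is consistent with its action on
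$L^2(M)$. For $1<p<2$ the space $L^p(M)$ is a complex interpolation space
between $X^k(M)$ and $L^2(M)$ \cite[Section~2]{MMV1}. In the first case we use
the Marcinkiewicz theorem. Either way $m(\cL)$ is bounded on $L^p(M)$ for all
$p$ in $(1,2)$, and $\mathbf D_1$ is the union of the corresponding discs
$\mathbf D_p$.
\end{proof}

For instance, no smooth $m$ with $m(b)\neq0$ and with support in a sufficiently
small neighbourhood of $b$ gives a bounded operator from $X^k(M)$ to $L^1(M)$,
however large $k$ is.

\section{Random walks on hyperbolic groups}\label{s: groups}

Let $\Ga$ be a nonelementary hyperbolic group. Let $\nu$ be a symmetric
probability measure on $\Ga$ whose support is finite and generates $\Ga$.
Denote by $\cP$ the operator of right convolution with $\nu$, set
$\cL:=\cI-\cP$, and let $b>0$ be the bottom of the $\ell^2$ spectrum of $\cL$.
The Green function is
$G_\la=\sum_{n\geq0}(1-\la)^{-n-1}\cP^n$. It is finite at $\la=b$. By
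Gou\"ezel's strong uniform Ancona inequalities \cite[Section~2]{Go}, for each
$K$ the estimate \eqref{f: ancona} holds for the word distance, whenever
$0\leq\la\leq b$, $d(x,x')\leq K$ and $d(y,y')\leq K$.

\begin{theorem}
Parts {\rm(i)} and {\rm(ii)} of Theorem~\ref{t: main}, and
Theorem~\ref{t: CS}, hold for $\cL=\cI-\cP$ on $\Ga$, with $G_\la$ in place of
$g_\la$. If the walk is aperiodic, then for each $x$ in $\Ga$ there is an
asymptotic expansion
\[
\nu^{*n}(x)\sim(1-b)^n\,n^{-3/2}\sum_{j=0}^\infty C_j(x)\,n^{-j},
\qquad C_0(x)>0 .
\]
\end{theorem}

\begin{proof}
Being finitely generated, $\Ga$ is the deck group of a connected normal
covering $M$ of a closed surface. This covering is quasi-isometric to $\Ga$,
hence hyperbolic. Let $\mu$ be the counting measure on the orbit $\Ga o$. Then
the Standing assumptions~\ref{sa} hold. Choose a nonnegative $\phi$ in
$C_c^\infty(M)$ with $\phi(o)=1$ and $\sum_\ga\phi(\ga^{-1}\cdot)=1$, and set
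\[
g_\la(x,y):=\sum_{u,v\in\Ga}\phi(u^{-1}x)\,\phi(v^{-1}y)\,G_\la(u,v).
\]
Then $g_\la(uo,vo)=G_\la(u,v)$. We check that $\{g_\la\}$ is a Green family.
Continuity in $\la$ is clear. The resolvent identity gives (G2) with $\kappa=0$
and $r_\la=0$, and Pringsheim's theorem gives (G3).

Near a given point of $M\times M$, only pairs $(u,v)$ within a bounded distance
of some $(u_0,v_0)$ contribute to the sum. For these pairs, by the Harnack
inequality and \eqref{f: ancona},
\[
G_\la(u,v)/G_\la(u_0,v_0)=\beta_u\,\beta'_v+O(\e^{-\al_0d(u_0,v_0)}),
\qquad\beta_u\asymp1,\quad\beta'_v\asymp1 .
\]
So, locally, $g_\la/G_\la(u_0,v_0)$ equals a product $\beta(x)\,\beta'(y)$, up
to an error that is $O(\e^{-\al_0d(u_0,v_0)})$ in $C^2$. The factors are
comparable to $1$ and have bounded derivatives. Since word distance and
Riemannian distance are comparable on the orbit, (G1) holds, possibly with a
smaller $\al_0$.

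Thus Theorem~\ref{t: continuation} applies. The proofs of
Theorem~\ref{t: main}~(i) and~(ii) and of Theorem~\ref{t: CS} now apply without
change, with $G^0_\la=0$ and $L^p(\mu)=\ell^p(\Ga)$.

Suppose that the walk is aperiodic. Then $\theta:=\nu^{*i}(e)>0$ for some odd
$i$. The operator $\cP^i-\theta\cI$ has a nonnegative symmetric kernel, so its
norm is the top of its spectrum, namely $(1-b)^i-\theta$. It follows that
$-(1-b)$ is not in the spectrum of $\cP$. Hence, up to an error exponentially
smaller than $(1-b)^n$,
\[
\nu^{*n}(x)=\frac1\pi\int_b^{b+\vep^2/2}(1-\la)^n\sqrt{\la-b}\
\Phi_\la(e,x)\wrt\la .
\]
The substitution $1-\la=(1-b)\,\e^{-s}$ and Watson's lemma give the expansion,
and $C_0(x)>0$ because $\Phi_b>0$.
\end{proof}

\end{document}
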